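\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\bL}{\overline{\mathcal L}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\IS}{\mathcal I\cap\mathcal S}
\newcommand{\uG}{\underline G}
\newcommand{\av}[1]{\langle #1\rangle_N}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[The microscopic Riemann problem]{Oleinik's Condition and the Microscopic Riemann Problem for General Exclusion Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
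\keywords{Attractiveness, couplings, second class particle, travelling waves, non-convex flux, Riemann problem.}
\subjclass[2020]{Primary 60K35; Secondary 82C22, 35L67.}

\begin{abstract}
The shocks of a scalar conservation law are selected by Oleinik's entropy condition. We show that this condition also governs attractive exclusion processes at the scale of the lattice. For every irreducible attractive exclusion process of finite range on $\Z$, two equilibria satisfying the strict Oleinik condition are joined by a travelling wave, that is, by an invariant measure for the process seen from a second class particle. The invariant measures need not be known, the flux need not be convex, and the shock may be sonic. For processes with a graphical construction we solve the whole Riemann problem as seen from the second class particle. Its environment converges, outside a set of times of density zero, to a mixture of equilibrium states and travelling waves which is read off the convex envelope of the flux. The proofs rest on counting inversions in an ordered family of second class particles.
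\end{abstract}
\maketitle

\section{Introduction}

In an exclusion process, particles jump on a lattice with at most one particle per site. On the Euler scale, the density of an attractive exclusion process on $\Z$ is described by a conservation law $\partial_tu+\partial_xG(u)=0$, whose solutions contain shocks and rarefaction fans. It is natural to ask what these look like on the lattice itself, and in particular whether a shock has a width of order one. Since the position of a shock fluctuates, one observes it from a \emph{second class particle}, the single discrepancy between two coupled copies of the process.

For the nearest neighbor asymmetric simple exclusion process, Ferrari, Kipnis and Saada \cite{FKS} and Ferrari \cite{F} constructed invariant measures, seen from a second class particle, with different densities at $-\infty$ and $+\infty$. Their argument uses the explicit blocking measures of that model. These travelling waves were computed exactly in \cite{DJLS,DLS}, and product waves were found for special rates and densities in \cite{Ba,BFKR}. For simple exclusion with finite range jumps, Bramson and Mountford \cite{BM} treated the shock between densities $0$ and $1$. The general existence problem is stated by Ferrari, Lebowitz and Speer \cite{FLS}. They point out that for configuration dependent rates it is unclear what to conjecture, even between densities $0$ and $1$.

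Gobron and Saada \cite{GS} characterized the attractive exclusion processes with configuration dependent rates, and described their translation invariant equilibria. These equilibria are in general not explicit, and $G$ is in general neither convex nor concave. The hydrodynamic limit can nevertheless be proved in such situations \cite{BGRS,BGRS2}. The macroscopic motion of a second class particle has also been studied in several classes of models \cite{R,FK,S,BN}. None of these results describes a shock on the lattice scale.

In this work we give such a description. We first prove that every shock satisfying Oleinik's condition strictly has a travelling wave. We then consider an arbitrary step between two equilibria, for processes with a graphical construction. The second class particle picks a density uniformly between the two sides of the step. It sees the corresponding equilibrium if this density lies in a fan of the entropy solution, and a travelling wave if it lies inside a shock. In particular the strict Oleinik condition is also necessary for the step to remain sharp.

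As in \cite{FKS,F}, we embed the second class particle in a family of positive density. The law of this family cannot be computed here, so we use the total order given by its priorities. The number of inversions of this order grows at a rate given by the flux around the particle. A lower bound on this number then rules out all densities which the entropy solution does not use. Convergence comes from a second count: the number of pairs on which two coupled orders disagree cannot increase.

Two limitations should be stated. Our convergence allows an exceptional set of times of density zero. Also, we do not decide whether a finite range process has an equilibrium at every density. The theorems hold whether or not it does.

Section \ref{sec:model} contains the model and the results. In Section \ref{sec:main} we construct the couplings and deduce the theorems from a series of propositions. Section \ref{sec:appl} gives examples, and the propositions are proved in Section \ref{sec:tech}.

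\section{Model and Main Results}\label{sec:model}

Let $\Omega=\{0,1\}^\Z$ and $\tau_x\eta=\eta(x+\cdot)$. We consider the generator
\begin{equation}\label{gen}
\cL f(\eta)=\sum_{x,y}\eta(x)(1-\eta(y))\Gamma_\eta(x,y)\,[f(\eta^{x,y})-f(\eta)],
\end{equation}
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. The rates are translation invariant and of finite range: the jumps have bounded length, and $\Gamma_\eta(x,y)$ depends only on sites at bounded distance from $x$. A pair $(\xi,\zeta)$ has a positive discrepancy at $x$ if $\xi(x)>\zeta(x)$, and a negative one if $\xi(x)<\zeta(x)$. We assume throughout the following two conditions.

\medskip
\noindent\textbf{(A)} \emph{There are an integer $R$ and a translation invariant Markov coupling $\bL$ of two copies of the process with the following properties. Each transition takes place in an interval of length $R$, its rate depends only on the sites within distance $R$ of that interval, and it does not increase the number of discrepancies.}

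\smallskip
\noindent\textbf{(I)} \emph{From any pair with discrepancies of both signs, some finite sequence of transitions of $\bL$ decreases the number of discrepancies.}

\medskip
Every monotone process \eqref{gen} satisfies (A). Indeed \cite{GS} constructs a coupling under which discrepancies do not increase, and this coupling is translation invariant and local when the auxiliary sets of that construction are listed in the order of $\Z$. Condition (I) is the usual irreducibility; see Section \ref{sec:appl}. A transition which decreases the number of discrepancies removes as many positive as negative ones, and we say that it \emph{annihilates} them.

For our second theorem we need a graphical construction.

\medskip
\noindent\textbf{(G)} \emph{There are rates $\lambda_1,\dots,\lambda_n>0$ and nondecreasing maps $M_1,\dots,M_n$ of $\{0,1\}^\Lambda$, for a finite interval $\Lambda$, which conserve the number of particles. The process applies each translate of $M_i$ at rate $\lambda_i$, and $\bL$ applies the same map to both copies.}

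\medskip
Such a coupling satisfies (A), because $M_i\xi\vee M_i\zeta\le M_i(\xi\vee\zeta)$.

Let $\IS$ be the set of invariant and translation invariant probability measures. Let $j(\eta)$ be the net rate at which particles cross the bond $(0,1)$ to the right. The next statement is essentially that of \cite{L1,BGRS,GS}; we include a proof because we also need mixing.

\begin{proposition}\label{p:eq}
1) Every invariant and translation invariant measure of $\bL$ is carried by $\{\xi\le\zeta\}\cup\{\xi\ge\zeta\}$.

2) The measures in $\IS$ are the mixtures of a stochastically increasing family $(\mu_c)_{c\in\cR}$, where $\cR\subset[0,1]$ is closed. Each $\mu_c$ has density $c$ and is mixing under translations. The flux $G(c)=\mu_c(j)$ is Lipschitz on $\cR$.
\end{proposition}

Let $e_x$ be the configuration with a single particle, at $x$. Under $\bL$, a pair $(\eta,\eta+e_0)$ evolves as $(\eta_t,\eta_t+e_{X_t})$. We call $X_t$ the second class particle. The process \emph{seen from the second class particle} is $\tau_{X_t}\eta_t$, a Feller process on $\{\eta:\eta(0)=0\}$.

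\begin{definition}
A \emph{travelling wave from $\mu_a$ to $\mu_b$} is an invariant probability measure $\pi$ for the process seen from the second class particle, such that the law $\tau_x\pi$ of $\tau_x\eta$ tends to $\mu_a$ as $x\to-\infty$ and to $\mu_b$ as $x\to+\infty$.
\end{definition}

Fix $a<b$ in $\cR$; decreasing steps are treated by reflection. Put $v=(G(b)-G(a))/(b-a)$. The \emph{strict Oleinik condition} is
\begin{equation}\label{O}
\cR\cap(a,b)\ne\emptyset\quad\text{and}\quad G(c)>G(a)+v(c-a)\ \text{ for all }c\in\cR\cap(a,b).
\end{equation}

Let $(\zeta^c_0)_{c\in\cR}$ be any translation invariant coupling of the measures $\mu_c$ which is nondecreasing in $c$. One exists by Proposition \ref{p:eq} and compactness. Condition on $\zeta_0^a(0)<\zeta^b_0(0)$, and start from
\[
\eta_0(x)=\zeta_0^a(x)\ \ (x\le0),\qquad \eta_0(x)=\zeta_0^b(x)\ \ (x>0),\qquad X_0=0 .
\]
When the $\mu_c$ are Bernoulli measures, this includes the usual product step. Let $\pi_t$ be the law of $\tau_{X_t}\eta_t$. A \emph{Ces\`aro limit} of $(\pi_t)$ is a limit point of $T^{-1}\int_0^T\pi_t\,dt$ as $T\to\infty$.

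\begin{theorem}\label{t:1}
If \eqref{O} holds, every Ces\`aro limit of $(\pi_t)$ is a travelling wave from $\mu_a$ to $\mu_b$. Starting from such a limit, $X_t/t\to v$ almost surely.
\end{theorem}

For general $a<b$, let $\uG$ be the largest convex function on $[a,b]$ which is at most $G$ on $\cR\cap[a,b]$. Let
\[
\cC=\{c\in\cR\cap[a,b]:\ G(c)=\uG(c)\}.
\]
This set is closed and contains $a$ and $b$. On each component $(l,r)$ of $[a,b]\setminus\cC$ the function $\uG$ is affine. If the component meets $\cR$, then $(l,r)$ satisfies \eqref{O} and we call it a \emph{shock interval}. Otherwise we call it a \emph{gap}. There are no gaps when $\cR=[0,1]$.

\begin{theorem}\label{t:2}
Assume (G), and let $a<b$ be any two points of $\cR$. There is a probability measure $\pi^{a,b}$, independent of the choice of $(\zeta_0^c)$, such that for all continuous $f$,
\[
\lim_{T\to\infty}\frac1T\int_0^T|\pi_t(f)-\pi^{a,b}(f)|\,dt=0 .
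\]
Moreover $X_t/t$ converges in law to $\uG'(U)$, with $U$ uniform on $[a,b]$, and
\[
\pi^{a,b}=\frac1{b-a}\int_a^b\pi_{(\theta)}\,d\theta .
\]
For almost every $\theta$, the measure $\pi_{(\theta)}$ is invariant for the process seen from the second class particle, and it is described as follows.

1) If $\theta\in\cC$, then $\pi_{(\theta)}$-almost surely $n^{-1}\sum_{x=1}^nf(\tau_{\pm x}\eta)\to\mu_\theta(f)$, for both signs and all continuous $f$.

2) If $\theta$ lies in a shock interval $(l,r)$, then $\pi_{(\theta)}=\pi^{l,r}$, and this is a travelling wave from $\mu_l$ to $\mu_r$.

3) If $\theta$ lies in a gap $(l,r)$, then $\pi_{(\theta)}=\pi^{l,r}$, and $(2n+1)^{-1}\sum_{|x|\le n}\tau_x\pi^{l,r}\to(\mu_l+\mu_r)/2$.
\end{theorem}

\begin{corollary}\label{c:1}
Assume (G) and $\cR\cap(a,b)\neq\emptyset$. Then $\pi^{a,b}$ is a travelling wave from $\mu_a$ to $\mu_b$ if and only if \eqref{O} holds.
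\end{corollary}

\section{Proofs of main theorems and coupling constructions}\label{sec:main}

Throughout, $\delta=b-a$, and $C$ denotes constants which may change from line to line.

\subsection{An ordered family of second class particles}
We now remove the conditioning at the origin. Put $\alpha_0=\zeta_0^a$, $\beta_0=\zeta_0^b$ and $D_0=\{x:\alpha_0(x)<\beta_0(x)\}$. For $k\in\Z$, let $\eta_0^k$ be equal to $\alpha_0$ on $(-\infty,k]$ and to $\beta_0$ on $(k,\infty)$.

\begin{proposition}\label{p:chain}
The processes $(\eta_t^k)_{t\ge0}$, $k\in\Z$, can be constructed on one probability space so that:

1) each pair $(\eta^k,\eta^{k-1})$ is a Markov process with generator $\bL$, with respect to the filtration of the whole family;

2) the law of the family is invariant under the simultaneous shift of the index $k$ and of space;

3) the monotone limits $\alpha_t=\lim_{k\to+\infty}\eta_t^k$ and $\beta_t=\lim_{k\to-\infty}\eta^k_t$ have laws $\mu_a$ and $\mu_b$.
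\end{proposition}

For $k\in D_0$ we have $\eta_t^{k-1}=\eta_t^k+e_{X_t^k}$, and we call $X^k_t$ a \emph{marker}. For $k\notin D_0$ the two processes coincide. The markers occupy exactly the sites where $\alpha_t<\beta_t$. We order these sites by declaring $X_t^k\prec_tX_t^m$ when $k<m$. We write $\PP^0$ and $\E^0$ for conditioning on $0\in D_0$. Under $\PP^0$, the pair $(\eta^0,X^0)$ is the process of Section \ref{sec:model}.

Consider the compact space of triples $\omega=(\alpha,\beta,\prec)$, where $\alpha\le\beta$ and $\prec$ is a strict total order on $D=\{x:\alpha(x)<\beta(x)\}$. The notation $x\prec y$ includes the condition $x,y\in D$. To each $z\in D$ we attach the configuration
\[
\eta^{[z]}(x)=\alpha(x)+\one\{z\prec x\}.
\]

\begin{definition}
A \emph{state} of type $(a,b)$ is a translation invariant law $Q$ on such triples under which $\alpha\sim\mu_a$ and $\beta\sim\mu_b$. We put $Q^0=Q(\,\cdot\mid0\in D)$, write $\eta=\eta^{[0]}$, and denote by $\pi_Q$ the law of $\eta$ under $Q^0$. The state is \emph{steady} if $\pi_Q$ is invariant for the process seen from the second class particle. It is \emph{pure} if $(2n+1)^{-1}\sum_{|x|\le n}\tau_x\pi_Q\to(\mu_a+\mu_b)/2$.
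\end{definition}

The law $Q_t$ of $\omega_t=(\alpha_t,\beta_t,\prec_t)$ is a state. We use repeatedly the mass transport principle \cite[Chapter 8]{LP}: if $F(k,m)$ is covariant under the shift, and nonnegative or absolutely summable in mean, then $\E\sum_mF(0,m)=\E\sum_kF(k,0)$. Take $F(k,x)=\one\{k\in D_0,\,X_t^k=x\}f(\tau_x\omega_t)$. This shows that, under $\PP^0$, the law of $\omega_t$ seen from $X^0_t$ is $Q_t^0$. In particular $\pi_t=\pi_{Q_t}$. By the Feller property, every Ces\`aro limit of $(Q_t)$ is a steady state.

\subsection{Proof of Theorem \ref{t:1}}
Fix a smooth function $\phi$ with $\phi=1$ on $(-\infty,-1]$, $\phi'<0$ on $(-1,1)$ and $\phi(-s)=1-\phi(s)$. Put
\[
\phi_N(x)=\phi(x/N),\qquad w_N(x)=\phi_N(x)-\phi_N(x+1),\qquad \av f(\eta)=\sum_{x\in\Z}w_N(x)f(\tau_x\eta).
\]
The number of inversions involving marker $0$ and a marker of larger index is
\[
V_t=\#\{k\in D_0:\ k>0,\ X_t^k<X_t^0\}.
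\]
The first proposition relates its growth to the flux around the marker.

\begin{proposition}\label{p:sum}
Every Ces\`aro limit $Q$ of $(Q_t)$ satisfies
\[
\limsup_{N\to\infty}\pi_Q(\av j)\le\frac{G(a)+G(b)}2-\frac12\liminf_{t\to\infty}\frac{\E^0V_t}t .
\]
\end{proposition}

\begin{proposition}\label{p:pure}
Suppose that $G(c)>G(a)+v(c-a)$ for all $c\in\cR\cap(a,b)$, this set being possibly empty. Every steady state $Q$ of type $(a,b)$ satisfies
\[
\liminf_{N\to\infty}\pi_Q(\av j)\ge\frac{G(a)+G(b)}2 .
\]
If $\pi_Q(\av j)$ converges to the right hand side, then $Q$ is pure.
\end{proposition}

A pure state could a priori alternate between long stretches of the two equilibria. The next proposition excludes this.

\begin{proposition}\label{p:wave}
Under \eqref{O}, if $Q$ is a pure steady state of type $(a,b)$, then $\pi_Q$ is a travelling wave from $\mu_a$ to $\mu_b$. Starting from $\pi_Q$, we have $X_t/t\to v$ almost surely.
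\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:1}]
By compactness, a Ces\`aro limit of $(\pi_t)$ has the form $\pi_Q$ for a Ces\`aro limit $Q$ of $(Q_t)$. Since $V_t\ge0$, Propositions \ref{p:sum} and \ref{p:pure} show that $Q$ is pure. Proposition \ref{p:wave} concludes.
\end{proof}

\subsection{Proof of Theorem \ref{t:2}}
We now assume (G). Fix a countable dense subset $\cC_0$ of $\cC$ which contains $a$, $b$ and the endpoints of all components of $[a,b]\setminus\cC$. Drive all the $\eta^k$, and all the $\zeta^c$ with $c\in\cC_0$, by the same Poisson clocks. This family has the properties of Proposition \ref{p:chain}, with $\alpha=\zeta^a$ and $\beta=\zeta^b$.

The process $\omega_t$ is then itself Markov. Indeed, in a window containing $n$ markers, add them to $\alpha$ one at a time, starting from the largest for $\prec$. This gives an increasing chain of $n+1$ configurations. Its image by $M_i$ is a chain of the same kind, which gives the new positions of the markers. We append $(\zeta^c)_{c\in\cC_0}$ to $\omega$, and keep the notation $Q_t$ for the joint law. The resulting process is Feller, since only finitely many clocks influence a finite window in finite time. By mass transport, every state which is invariant for this process is steady.

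We will use the following standard fact, for this process as well as for $\bL$.

\medskip
\noindent\textbf{(S)} \emph{The support of an invariant measure is stable under every transition of positive rate.}

\medskip
\noindent To see it, integrate the generator applied to the indicator of a cylinder set of measure zero.

Let $A_t^c$ be the number of pairs of discrepancies between $\eta^0$ and $\zeta^c$ annihilated up to time $t$.

\begin{proposition}\label{p:macro}
We have $\E A^c_t=o(t)$ for every $c\in\cC_0$. Under $\PP^0$, the ratio $X^0_t/t$ converges in law to $\uG'(U)$, and
\[
\lim_{t\to\infty}\frac{\E^0V_t}{t}=G(a)+G(b)-\frac2\delta\int_a^b\uG(\theta)\,d\theta .
\]
\end{proposition}

Let $Q$ be an invariant and translation invariant law for $(\omega,(\zeta^c))$ under which $\zeta^c\sim\mu_c$ is nondecreasing in $c$, with $\zeta^a=\alpha$ and $\zeta^b=\beta$. We call $Q$ \emph{layered} if almost surely, for all $c\in\cC_0$,
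\[
x\prec y\ \text{ and }\ \zeta^c(x)=1\quad\Longrightarrow\quad\zeta^c(y)=1 .
\]
In that case, for each component $(l,r)$, the set $\{\zeta^l<\zeta^r\}$ is an interval of the order $\prec$. The restriction of $\prec$ to it, together with $\zeta^l$ and $\zeta^r$, therefore defines an invariant state $Q_{l,r}$ of type $(l,r)$. We call $Q$ \emph{admissible} if it is layered and all the $Q_{l,r}$ are pure.

The \emph{cell} of $x\in D$ is the interval with endpoints $\sup\{c:\zeta^c(x)=0\}$ and $\inf\{c:\zeta^c(x)=1\}$, where $c$ ranges over $\cC_0$. Under $Q^0$, the family $(\zeta^c(0))_c$ has the law of $(\one\{U\le c\})_c$. Thus the cell of $0$ is distributed as $\{U\}$ when $U\in\cC$, and as the closure of the component containing $U$ otherwise. If $Q$ is layered, then $Q^0$-almost surely
\begin{equation}\label{squeeze}
\zeta^c\le\eta\ \text{ if }\zeta^c(0)=0,\qquad \eta+e_0\le\zeta^c\ \text{ if }\zeta^c(0)=1 .
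\end{equation}
The dynamics preserves these inequalities, so a marker keeps its cell.

Given that the cell of $0$ is $[l,r]$ with $l<r$, the law of $\eta$ is $\pi_{Q_{l,r}}$. If the cell is a point $\theta$, then almost surely $\theta$ is approached by $\cC_0$ from both sides. The law of each $\zeta^c$ under $Q^0$ is at most $\mu_c/\delta$. Hence \eqref{squeeze} and the ergodic theorem show that the empirical averages of $\eta$ converge to $\mu_\theta$ on both sides of the origin.

\begin{proposition}\label{p:unique}
Run two copies of $(\omega,(\zeta^c))$ with the same clocks. An invariant and translation invariant law for this pair, whose two marginals are admissible, is carried by the diagonal.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:2}]
Let $Q$ be a Ces\`aro limit of $(Q_t)$. We show that $Q$ is admissible.

Fix $c\in\cC_0$. The mean rate of annihilation between $\eta^0$ and $\zeta^c$, in a given window around $X^0_t$, tends to zero in time average by Proposition \ref{p:macro}. So on the support of $Q$, no map annihilates discrepancies between any $\eta^{[z]}$ and $\zeta^c$. By (S) and (I), these two configurations are comparable. If $\zeta^c(z)=1$, then $\eta^{[z]}\le\zeta^c$ because $\eta^{[z]}(z)=0$. Thus $Q$ is layered.

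By Propositions \ref{p:sum} and \ref{p:macro},
\begin{equation}\label{budget}
\limsup_{N\to\infty}\pi_Q(\av j)\le\frac1\delta\int_a^b\uG .
\end{equation}
Decompose the left hand side according to the cell of $0$. The contribution of the cells reduced to a point converges to $\delta^{-1}\int_\cC\uG$. By Proposition \ref{p:pure}, the contribution of a component $(l,r)$ has lower limit at least
\[
\frac{r-l}\delta\cdot\frac{G(l)+G(r)}2=\frac1\delta\int_l^r\uG .
\]
These bounds add up to the right hand side of \eqref{budget}. By Fatou's lemma each contribution converges to its bound. So every $Q_{l,r}$ is pure, and $Q$ is admissible.

Now run the original process together with a copy started independently from any admissible law $Q'$, using the same clocks. By Proposition \ref{p:unique}, every Ces\`aro limit of the joint law is carried by the diagonal. The probability that the two copies differ on a given finite window therefore tends to zero in time average. This shows that the admissible law $Q$ is unique, and gives the convergence, with $\pi^{a,b}=\pi_Q$.

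Let $\pi_{(\theta)}$ be the law of $\eta$ under $Q^0$, given that the cell of $0$ is the one corresponding to $U=\theta$. It is invariant for almost every $\theta$, since cells are preserved. Statement 1) was shown above. For a component $(l,r)$, the law $Q_{l,r}$ is admissible for the pair $(l,r)$, whose contact set is $\{l,r\}$. Hence $\pi_{Q_{l,r}}=\pi^{l,r}$. Statement 2) follows from Proposition \ref{p:wave}, and statement 3) is purity. The limit of $X_t/t$ is in Proposition \ref{p:macro}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:1}]
Sufficiency is Theorem \ref{t:1}. If \eqref{O} fails, the minimum of $G(c)-vc$ over $\cR\cap[a,b]$ is attained inside $(a,b)$. So $\cC_0$ contains some $c\in(a,b)$. By \eqref{squeeze}, $\eta\ge\zeta^c$ with $Q^0$-probability at least $(b-c)/\delta$, while $\eta\ge\zeta^a$ always. The mean density far to the left therefore exceeds $a$.
\end{proof}

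\section{Applications}\label{sec:appl}

\subsection{Processes with a simple exclusion part}
Let $p$ be a finite range kernel with $\sum_n[p^{*n}(z)+p^{*n}(-z)]>0$ for all $z\neq0$. Suppose that $\Gamma_\eta(x,y)=p(y-x)+\Gamma'_\eta(x,y)$, where the rates $\Gamma'$ are monotone. Use the basic coupling for $p$ and the coupling of \cite{GS} for $\Gamma'$. Then (A) holds, and (I) follows from the classical argument of \cite{L1}, which we recall.

Take a shortest $p$-path between two opposite discrepancies. Its inner sites carry no discrepancy. If there is no inner site, one jump annihilates the pair. If all inner sites are occupied, a jump along the last edge moves the final discrepancy one step back. Otherwise, move forward the common particles which precede the first empty inner site, and then move the initial discrepancy one step. In both of these cases the path gets shorter.

Theorem \ref{t:1} thus applies to all these processes. They include the attractive exclusion processes with speed change of \cite{GS}, whenever their rates have such a simple exclusion part.

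\subsection{A range 2 traffic model}
Take $1/2<p<1$, $\Gamma_\eta(x,x+1)=1$ and $\Gamma_\eta(x,x+2)=p\,\eta(x+1)$. This is a range 2 traffic model of \cite{GS}. At rate $1-p$ a particle tries to jump to $x+1$, and at rate $p$ it jumps to the first empty site among $x+1$, $x+2$. Both maps are nondecreasing, so (G) and (I) hold.

The equilibria are the Bernoulli measures, and $G(c)=c(1-c)(1+2pc)$ is neither convex nor concave. With $\kappa=1-1/(2p)$,
\[
G(c)-G(a)-v(c-a)=2p\,(c-a)(b-c)(a+b+c-\kappa).
\]
The increasing step therefore remains sharp if and only if $2a+b\ge\kappa$. The case of equality is a sonic shock, with $v=G'(a)$.

If $2a+b<\kappa<3b$, put $l=(\kappa-b)/2$. With probability $(l-a)/(b-a)$, the second class particle enters a fan and sees an equilibrium whose density is uniform on $[a,l]$. With the complementary probability it sees the sonic wave $\pi^{l,b}$.

\subsection{Models with unknown equilibria}
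Given a list $z_1,\dots,z_n$, let a particle at $x$ jump to the first empty site among $x+z_1,\dots,x+z_n$. This map is nondecreasing. Any combination of such maps with an irreducible simple exclusion part satisfies (G) and (I).

For instance, take $\Gamma_\eta(x,x+1)=2$ and $\Gamma_\eta(x,x+3)=\eta(x+1)$. The nontrivial Bernoulli measures are not invariant, and we know no formula for the equilibria or for $G$. Theorem \ref{t:2} applies nevertheless. More generally, as soon as $G$ is not affine on $\cR$, some increasing or decreasing step contains a shock interval, and travelling waves exist.

\section{Technical proofs}\label{sec:tech}

\begin{proof}[Proof of Proposition \ref{p:eq}]
1) Under such a measure the density of discrepancies is constant in time. So no annihilation is possible on its support, and we conclude by (S) and (I).

2) The density of a configuration is conserved, hence it is constant under an extremal element of $\IS$. Start $\bL$ from the product of two extremal elements and take a Ces\`aro limit. By 1), the two measures are ordered like their densities, and they are equal if the densities agree. Choquet's theorem gives the mixture representation, and the ordered couplings show that $G$ is Lipschitz. If $c_n\in\cR$ tends monotonically to $c$, the limit of $\mu_{c_n}$ has mean density $c$ and is comparable with every $\mu_{c_n}$. Its density is then $c$ almost surely, so $c\in\cR$.

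Let $S(t)$ be the semigroup, and start $\bL$ from $\mu_c\otimes\mu_c$. The density of discrepancies is nonincreasing, and it tends to $0$ by 1). Since the initial configurations are independent, $S(t)f\to\mu_c(f)$ in $L^1(\mu_c)$ for every local $f$. For fixed $t$ and local $f,g$, finite speed of propagation gives
\[
S(t)(f\cdot g\circ\tau_x)-S(t)f\cdot(S(t)g)\circ\tau_x\to0\quad\text{uniformly as }|x|\to\infty .
\]
Integrate against $\mu_c$, and let $|x|\to\infty$ and then $t\to\infty$. This proves mixing.
\end{proof}

In particular, under any measure in $\IS$, the density $\rho$ of the configuration lies in $\cR$ and the spatial average of $j$ equals $G(\rho)$, almost surely.

\begin{proof}[Proof of Proposition \ref{p:chain}]
Condition on the initial data. Let $P^k$ be the law, on path space, of the coupled process started from $(\eta_0^k,\eta_0^{k-1})$. The second marginal of $P^k$ is the first marginal of $P^{k-1}$. So there is a unique Markov chain indexed by $k\in\Z$, with values in path space, whose consecutive pairs have the laws $P^k$. Uniqueness gives 2), and the Feller property gives 3).

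Under $P^k$, each coordinate is Markov for the joint filtration. Hence the conditional law of one coordinate up to time $t$, given the whole path of the other, depends on the latter only up to time $t$. Iterate this along the chain. The conditional law of the whole family up to time $t$, given the paths of $\eta^k$ and $\eta^{k-1}$, then depends on these two paths only up to time $t$. This proves 1).
\end{proof}

The next lemma collects the properties shared by all states.

\begin{lemma}\label{l:state}
Let $Q$ be a state of type $(a,b)$, and put $q(x)=Q^0(x\prec0)$.

1) Under $Q^0$, the laws of $\alpha$ and $\beta$ are at most $\mu_a/\delta$ and $\mu_b/\delta$.

2) $Q^0(0\prec-x)=q(x)$ for all $x$.

3) $Q^0\big(\#\{y:|y|\le n,\ y\prec0\}<\varepsilon n\big)\le(\varepsilon+1/n)/\delta$ for all $\varepsilon>0$ and $n\ge1$.

4) If $n^{-1}\sum_{x=1}^nq(x)\to0$, then $q(n)\to0$ as $n\to+\infty$.
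\end{lemma}

\begin{proof}
Statement 1) holds because $Q(0\in D)=\delta$, and 2) is translation invariance. For 3), consider the markers of $\{1,\dots,n\}$ which have fewer than $\varepsilon n$ smaller markers within distance $n$. They are among the $\lceil\varepsilon n\rceil$ smallest markers of that interval. Take expectations.

For 4), if $n\prec0$, then every $z\in D\cap(0,n)$ satisfies $z\prec0$ or $n\prec z$. Therefore
\[
\delta\,q(n)\le Q\big(|D\cap(0,n)|<\delta n/2\big)+\frac4n\sum_{x=1}^{n-1}q(x).
\]
The first term tends to zero because $D$ has density $\delta$ almost surely.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sum}]
All sums over $k$ are over $k\in D_0$. Put
\[
Y_t=\sum_{k>0}\phi_N(X_t^k-X_t^0).
\]
Markers occupy distinct sites, so $|Y_t-V_t|\le2N+1$. Fix an integer $n\ge0$. Write $x_k=X^k_n$, $y_k=X^k_{n+1}$ and $m_k=|y_k-x_k|$. The jumps of a marker have bounded length and bounded rate, so the moments of $m_0$ are bounded uniformly in $n$. We decompose
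\begin{align*}
\phi_N(y_k-y_0)-\phi_N(x_k-x_0)={}&[\phi_N(y_k-x_0)-\phi_N(x_k-x_0)]\\
&+[\phi_N(x_k-y_0)-\phi_N(x_k-x_0)]+\epsilon_k ,
\end{align*}
where, with $m=m_k\vee m_0$,
\[
|\epsilon_k|\le CN^{-2}m^2\,\one\{|x_k-x_0|\le N+2m\}.
\]
By mass transport, the terms with $m_k>m_0$ contribute no more than those with $m_k\le m_0$. Since the $x_k$ are distinct,
\[
\E^0\sum_k|\epsilon_k|\le CN^{-2}\,\E^0[m_0^2(N+m_0)]\le C/N .
\]
In the same way the two brackets are absolutely summable in mean. Apply mass transport to the second bracket and use $\phi(-s)=1-\phi(s)$. We get
\begin{equation}\label{incr}
\E^0[Y_{n+1}-Y_n]=\E^0\Big(\sum_{k>0}-\sum_{k<0}\Big)[\phi_N(y_k-x_0)-\phi_N(x_k-x_0)]+O(1/N).
\end{equation}

By Proposition \ref{p:chain}, given the whole family up to time $n$, the $k$-th bracket in \eqref{incr} has the same conditional mean as
\[
-\int_n^{n+1}\sum_xw_N(x-x_0)\,[j(\tau_x\eta_s^{k-1})-j(\tau_x\eta_s^k)]\,ds .
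\]
The last difference vanishes unless $X^k_s$ is at bounded distance from $x$, so we may sum over $k$. The sum over $k>0$ telescopes to $j(\tau_x\eta^0_s)-j(\tau_x\alpha_s)$. The sum over $k<0$ telescopes to $j(\tau_x\beta_s)-j(\tau_x\eta_s^{-1})$. Replacing $\eta^{-1}$ by $\eta^0$, and $x_0$ by $X_s^0$, costs $O(1/N)$ in mean. Summing over $n<T$, for an integer $T$, we obtain
\[
\int_0^TQ_t^0\big[2\av j(\eta)-\av j(\alpha)-\av j(\beta)\big]\,dt=-\E^0V_T+O(N+T/N).
\]
Divide by $T$ and pass to the limit $Q$. Then let $N\to\infty$. By Lemma \ref{l:state} and the ergodic theorem, $\av j(\alpha)\to G(a)$ and $\av j(\beta)\to G(b)$ in $L^1(Q^0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pure}]
Put $\pi=\pi_Q$, and let $\nu$ be a limit point of $\sum_xw_N(x)\tau_x\pi$. It is translation invariant. For a local $f$, a bounded shift changes $\av f$ by $O(1/N)$. So the invariance of $\pi$ gives $\pi(\av{\cL f})=O(1/N)$, and $\nu\in\IS$.

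Since $\alpha\le\eta\le\beta$, Lemma \ref{l:state} gives $\mu_a\le\nu\le\mu_b$. The density $\rho$ under $\nu$ thus lies in $\cR\cap[a,b]$. By part 2) of the same lemma, $\eta-\alpha$ and $\beta-\eta$ have asymptotically the same mean weighted density. Hence $\nu(\rho)=(a+b)/2$, and
\[
\nu(j)=\nu(G(\rho))\ge\nu\big(G(a)+v(\rho-a)\big)=\frac{G(a)+G(b)}2 .
\]
Equality holds only if $\rho\in\{a,b\}$ almost surely.

Suppose that equality holds for all $\nu$. By the same arguments, any limit point of $(2n+1)^{-1}\sum_{|x|\le n}\tau_x\pi$ belongs to $\IS$ and has mean density $(a+b)/2$. It is at most a constant times some $\nu$, since $w_{4n}\ge1/(Cn)$ on $[-n,n]$. So its density lies in $\{a,b\}$, and it equals $(\mu_a+\mu_b)/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:wave}]
Put $\pi=\pi_Q$ and fix $c\in\cR\cap(a,b)$. By \eqref{O},
\[
v_-:=\frac{G(c)-G(a)}{c-a}>v_+:=\frac{G(b)-G(c)}{b-c}.
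\]
Start the coupled process $(\eta_t,\zeta_t)$ from $\pi\otimes\mu_c$. Positive discrepancies will move at speed $v_+$ and negative ones at speed $v_-$. A positive discrepancy to the left of a negative one must then have crossed it in the past, and crossings are rare. We make this precise with an interaction functional, in the spirit of Bony \cite{Bo} and of Tartar's div-curl argument \cite{T}.

\smallskip
\noindent$\bullet$ \emph{Local equilibrium.} Enlarge $R$ so that $j$ depends only on $[-R,R]$. Put $f_\pm(x)=(\eta(x)-\zeta(x))^\pm$ and
\[
j_\pm(x)=\pm[j(\tau_x\eta)-j(\tau_x\zeta)]\,\one\{\pm(\eta-\zeta)\ge0\text{ on }[x-R,x+R]\}.
\]
Let $\chi(x)$ indicate that there are discrepancies of both signs within distance $3R$ of $x$. A superscript $L$ denotes the average over $[x-L,x+L]$.

Fix $B>0$, and average the law of $\tau_x(\eta_t,\zeta_t)$ over $|x|\le BN$ and $0\le t\le BN$. Any limit point as $N\to\infty$ is invariant and translation invariant for $\bL$, hence carried by comparable pairs. Its second marginal is $\mu_c$.

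The law of $\tau_{X_t}\eta_t$ is $\pi$, and $|X_t|\le CBN$ for all $t\le BN$ with probability tending to one. So the first marginal is at most a constant times $\mu_a+\mu_b$, by purity. In the limit, therefore, either $\eta$ has density $a$ and $\eta\le\zeta$, or $\eta$ has density $b$ and $\eta\ge\zeta$. It follows that the space-time averages of the expectations of
\begin{equation}\label{oneblock}
\chi,\qquad|j_\pm^L-v_\pm f_\pm^L|,\qquad\Big|f_+^L-\frac{b-c}\delta|\eta^L-a|\Big|,\qquad\Big|f_-^L-\frac{c-a}\delta|\eta^L-b|\Big|
\end{equation}
tend to zero as $N\to\infty$ and then $L\to\infty$.

\smallskip
\noindent$\bullet$ \emph{The interaction functional.} Choose $T$ with $(v_--v_+)(T-1)\ge3$. Let $H(t,x,y)\ge0$ be smooth, with compact support contained in $\{t>T-1,\ y-x<3\}$. Put
\[
K(t,x,y)=\int_0^\infty H(t+s,x+v_+s,y+v_-s)\,ds .
\]
Then $K\ge0$ and $(\partial_t+v_+\partial_x+v_-\partial_y)K=-H$. The support of $K$ in $\{t\ge0\}$ is compact, and $K(0,x,y)=0$ for $x\le y$. Below, $H$, $K$ and the derivatives of $K$ are evaluated at $(t/N,x/N,y/N)$. Define
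\[
Z_t=\sum_{x<y}K\,f_+(x)f_-(y).
\]
This vanishes at $t=0$ and for $t\ge CN$. We claim that
\begin{equation}\label{bony}
\bL Z_t\le\frac1N\sum_{x<y}\big[\partial_xK\,j_+(x)f_-(y)+\partial_yK\,f_+(x)j_-(y)\big]+C+C\sum_{|x|\le CN}\chi(x).
\end{equation}

Consider a transition in an interval $J$. Suppose first that the discrepancies within distance $R$ of $J$ all have the same sign. The transition then moves them without crossing a discrepancy of the other sign. By summation by parts, it changes $Z_t$ by the sum over $x<y$ of the discrete gradient of $K$ in the corresponding variable, times the number of discrepancies crossing that bond, times the indicator of a discrepancy of the other sign. At a bond where $\chi=0$ all transitions are of this kind, and their total currents are $j_\pm$. A bond where $\chi=1$ contributes at most $C$. Replacing discrete gradients by derivatives costs at most $C$ in total.

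Any other transition has $\chi=1$ on $J$, and we check that it increases $Z_t$ by at most $C$. The pairs inside $J$ contribute at most $C$. For a site outside $J$, the weight $K\ge0$ is constant over $J$ up to $O(1/N)$, and the number of discrepancies of each sign in $J$ does not increase. Each of the $O(N)$ relevant outer sites thus contributes at most $C/N$. This proves \eqref{bony}.

Apply Dynkin's formula to $Z_t$, use \eqref{bony}, and divide by $N^2$. The last two terms of \eqref{bony} vanish in the limit, by \eqref{oneblock}. For fixed $y$, the function $x\mapsto\partial_xK\,\one\{x<y\}$ has bounded variation, and likewise with $x$ and $y$ exchanged. So we can pass to averages over blocks of size $L$, and replace $j_\pm$ by $v_\pm f_\pm$ using \eqref{oneblock}. We obtain
\[
\lim_{N\to\infty}N^{-3}\,\E\int_0^\infty\sum_{x<y}H\,f_+(x)f_-(y)\,dt=0 .
\]
By \eqref{oneblock} again, the same holds with $|\eta_t^L(x)-a|\,|\eta_t^L(y)-b|$ in place of $f_+(x)f_-(y)$, if $L\to\infty$ after $N$. Choose $H\ge1$ on the set where $T\le t\le T+1$, $0\le y-x\le2$ and $|x|\le C(T+1)+1$, with $C$ a bound on the speed of $X_t$. Restricting to sites within distance $N$ of $X_t$ and using the invariance of $\pi$, we get
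\begin{equation}\label{norev}
\lim_{L\to\infty}\limsup_{N\to\infty}N^{-2}\sum_{-N\le x<y\le N}\pi\big(|\eta^L(x)-a|\,|\eta^L(y)-b|\big)=0 .
\end{equation}

\smallskip
\noindent$\bullet$ \emph{Sharpness.} Away from the origin, $\eta(x)-\alpha(x)=\one\{0\prec x\}$ and $\beta(y)-\eta(y)=\one\{y\prec0\}$. By Lemma \ref{l:state}, $\alpha^L(x)\to a$ and $\beta^L(x)\to b$ in $L^1(Q^0)$, uniformly in $x$. So \eqref{norev} gives
\[
\sum_{-N\le x<y\le N}Q^0(y\prec0\prec x)=o(N^2).
\]
Let $\varepsilon>0$ and $n=\lfloor\varepsilon N\rfloor$. Outside an event of probability $(\varepsilon+1/n)/\delta$, at least $\varepsilon n$ sites $y\in[-n,n]$ satisfy $y\prec0$. All of them lie to the right of every $x<-n$. Hence
\[
\frac1N\sum_{x=1}^Nq(x)=\frac1N\sum_{x=-N}^{-1}Q^0(0\prec x)\le\varepsilon+\frac{\varepsilon+1/n}\delta+\frac{o(N^2)}{\varepsilon nN}.
\]
The Ces\`aro means of $q$ thus tend to zero, and Lemma \ref{l:state} gives $q(x)\to0$ as $x\to+\infty$. For $x>0$,
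\[
Q^0(\eta(-x)\neq\alpha(-x))=Q^0(\eta(x)\ne\beta(x))=q(x).
\]
The laws of $\alpha$ and $\beta$ have bounded densities with respect to the mixing measures $\mu_a$ and $\mu_b$. So $\pi$ is a travelling wave from $\mu_a$ to $\mu_b$.

\smallskip
\noindent$\bullet$ \emph{Speed.} Let $d(\eta)$ be the instantaneous drift of the second class particle. Let $\psi$ be smooth with compact support and $\psi(0)=1$. The generator of the process seen from the particle, applied to $\sum_x\psi(x/N)\eta(x)$, gives
\[
\frac1N\sum_x\psi'(x/N)\,[j(\tau_x\eta)-d(\eta)\eta(x)]+O(1/N).
\]
This converges in $L^1(\pi)$ to $\delta\,(d(\eta)-v)$. Hence the conditional mean of $d$, given the invariant $\sigma$-field of the stationary process, is $v$. The difference $X_t-\int_0^td(\tau_{X_s}\eta_s)\,ds$ is a martingale with bounded jumps and rates. The ergodic theorem concludes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:macro}]
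Define the height function of $\eta^0$ by $h_t(x)-h_t(x-1)=\eta_t^0(x)$, where $-h_t(0)$ is the net number of particles that have crossed $(0,1)$ to the right. Define $h^c_t$ in the same way for $\zeta^c$.

Initially the positive discrepancies of $(\eta^0,\zeta^c)$ lie in $(0,\infty)$ and the negative ones in $(-\infty,0]$. We have
\begin{equation}\label{height}
h_t(x)-h_t^c(x)=\sum_{y\le x}(\eta^0_t-\zeta^c_t)^+(y)+\sum_{y>x}(\eta^0_t-\zeta^c_t)^-(y)+A^c_t\ \ge A_t^c .
\end{equation}
Indeed, the identity holds at time $0$, both sums are finite by finite speed of propagation, and every transition changes the two sides by the same amount.

The average $\sum_xw_N(x)h_t^c(x)$ is within $N+1$ of $h^c_t(0)$. Its drift is $-\av j(\zeta_t^c)$, and its martingale part is $O(\sqrt t)$ in $L^2$. By the spatial ergodic theorem, for each $s\in\R$,
\begin{equation}\label{eqheight}
t^{-1}h^c_t(\lfloor st\rfloor)\to cs-G(c)\quad\text{in }L^1 .
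\end{equation}
Put $u(s)=\max_{c\in\cR\cap[a,b]}[cs-G(c)]$. The maximum is attained on $\cC$. By \eqref{height} and \eqref{eqheight}, the negative part of $t^{-1}h_t(\lfloor st\rfloor)-u(s)$ tends to zero in $L^1$.

For the upper bound we average along a ray, as in \cite{AV}. Put
\[
\nu_{T,N}=\frac1T\int_0^T\sum_xw_N(x-st)\,\mathrm{Law}(\tau_x\eta^0_t)\,dt .
\]
This measure lies between $\mu_a$ and $\mu_b$. Dynkin's formula gives $\nu_{T,N}(\cL f)=O(1/T+1/N)$ for local $f$. So its limit points, as $T\to\infty$ and then $N\to\infty$, are mixtures of the $\mu_c$ with $c\in[a,b]$. Dynkin's formula for $\sum_xw_N(x-st)h_t(x)$ gives
\[
T^{-1}\E h_T(\lfloor sT\rfloor)=\nu_{T,N}\big(s\,\eta(0)-j\big)+O(1/N+N/T).
\]
The upper limit of the left hand side is thus at most $u(s)$. Therefore $t^{-1}h_t(\lfloor st\rfloor)\to u(s)$ in $L^1$. Since heights are $1$-Lipschitz, the same holds for the supremum of the error over $s$ in a compact set.

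For $c\in\cC_0$, choose $s$ with $u(s)=cs-G(c)$. Then \eqref{height} gives $\E A_t^c=o(t)$.

Next, $h_t(x)-h_t^a(x)$ is the number of markers $k>0$ with $X^k_t\le x$. By translation invariance its mean is $\delta\,\E^0(x-X^0_t)^+$. Hence, for every $s$,
\[
\delta\,\E^0\big(s-X_t^0/t\big)^+\to u(s)-as+G(a)=\int_a^b(s-\uG'(\theta))^+\,d\theta .
\]
This proves that $X_t^0/t$ converges in law to $\uG'(U)$, by the argument of \cite{FK,BN}.

Finally $V_t=(h_t-h^a_t)(X_t^0)$. The ratio $X_t^0/t$ is bounded in $L^2$, and $\PP^0\le\PP/\delta$. Since $u(\uG'(\theta))=\theta\,\uG'(\theta)-\uG(\theta)$ for almost every $\theta$,
\[
\frac{\E^0V_t}t\to G(a)+\frac1\delta\int_a^b\big[(\theta-a)\,\uG'(\theta)-\uG(\theta)\big]\,d\theta .
\]
An integration by parts finishes the proof.
\end{proof}

The last proof needs a combinatorial fact. Consider two orders $\prec$ and $\prec'$ with the same $\alpha$ and $\beta$. Let $d(x,y)=1$ if $x,y\in D$ are ordered differently by $\prec$ and $\prec'$, and $d(x,y)=0$ otherwise. Let $\kappa$ be the number of unordered pairs in $\Lambda$ with $d=1$.

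\begin{lemma}\label{l:bruhat}
Applying $M_i$ to both orders does not increase $\kappa$. If it leaves $\kappa$ unchanged, then for all $y,z\in D$ it annihilates no discrepancy between $\eta^{[y]}$ and $\eta'^{[z]}$.
\end{lemma}

\begin{proof}
Let $B_k$ and $B'_k$ be the sets of the $k$ largest markers of $\Lambda$ for the two orders. Let $\sigma$ be the permutation which sends the rank of a marker of $\Lambda$ for $\prec$ to its rank for $\prec'$, counting from the largest. Then $\kappa$ is the number of inversions of $\sigma$, and
\[
|B_k\cap B'_m|=\#\{n\le k:\sigma(n)\le m\}.
\]
The map $M_i$ does not increase the number of discrepancies between $\alpha+\one_{B_k}$ and $\alpha+\one_{B'_m}$. So none of the numbers $|B_k\cap B'_m|$ decreases. By \cite[Theorem 2.1.5]{BB}, this means that the new permutation is below $\sigma$ in the Bruhat order. It therefore has strictly fewer inversions than $\sigma$, unless it equals $\sigma$. In the latter case all the numbers $|B_k\cap B_m'|$ are unchanged. Since $\eta^{[y]}$ and $\eta'^{[z]}$ restrict on $\Lambda$ to configurations of the above form, the lemma follows.
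\end{proof}

\begin{proof}[Proof of Proposition \ref{p:unique}]
Let $\overline Q$ be the joint law. For each $c$, the two copies of $\zeta^c$ are comparable by Proposition \ref{p:eq}. They have the same density, so they coincide. We are left with two orders $\prec$ and $\prec'$ on the same set $D$, with the same cells. Both orders are layered, so $d(x,y)=1$ implies that $x$ and $y$ have the same cell.

Let $\psi\ge0$ be smooth, even, compactly supported, and equal to $1$ near $0$. Let $\Delta_i$ denote the change caused by $M_i$ acting on $\Lambda$. Apply the invariance of $\overline Q$ to $\sum_y\psi(y/N)d(0,y)$, and use translation invariance. For large $N$ we get
\begin{equation}\label{kendall}
\sum_i\lambda_i\overline Q(-\Delta_i\kappa)=\sum_i\lambda_i\sum_{y\notin\Lambda}\overline Q\Big(\Delta_i\sum_{x\in\Lambda}\psi\Big(\frac{x-y}N\Big)d(x,y)\Big).
\end{equation}
For $y\in D\setminus\Lambda$ we have $d(x,y)=|\eta^{[y]}(x)-\eta'^{[y]}(x)|$, and both configurations are transformed by $M_i$. Hence $\Delta_i\sum_{x\in\Lambda}d(x,y)\le0$. Define
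\[
\Phi(\xi,\zeta)=\sum_i\lambda_i\sum_{x\in\Lambda}x\,\big(|M_i\xi-M_i\zeta|-|\xi-\zeta|\big)(x).
\]
Expand $\psi$ to first order at $-y/N$, and move the origin to $y$. The right hand side of \eqref{kendall} is then at most
\begin{equation}\label{kflux}
\frac\delta N\sum_x\psi'(x/N)\,\overline Q^0\big(\Phi(\tau_x\eta,\tau_x\eta')\big)+O(1/N).
\end{equation}

For $z\in D$ with cell $[l,r]$, put $v(z)=(G(r)-G(l))/(r-l)$ if $l<r$, and $v(z)=0$ if $l=r$. This function is bounded. We claim that $\Phi(\tau_x\eta,\tau_x\eta')$ can be replaced by $v(0)\,d(0,x)$ in \eqref{kflux}, with an error $o(1)$. By dominated convergence it is enough to treat separately the cells reduced to a point and each component.

If the cell of $0$ is a point, \eqref{squeeze} shows that $\eta$ and $\eta'$ differ on a set of density zero. The claim is then clear, since $\Phi(\xi,\xi)=0$.

Suppose that the cell is $[l,r]$ with $l<r$. Then $\eta$ and $\eta'$ lie between $\zeta^l$ and $\zeta^r$. Cut the support of $\psi(\cdot/N)$ into blocks of length $L$, and let $N\to\infty$ and then $L\to\infty$. By purity, on all but a vanishing mean fraction of the blocks, each of $\eta$ and $\eta'$ agrees with $\zeta^l$ or with $\zeta^r$ except at a vanishing fraction of the sites. If both are close to the same configuration, the block averages of $\Phi$ and of $d(0,\cdot)=|\eta-\eta'|$ are small. Otherwise these averages are close to those for the pair $(\zeta^l,\zeta^r)$. On an ordered pair, $\Phi$ is the difference of the mean displacement rates of the two configurations. So the two averages are close to $G(r)-G(l)$ and $r-l$, whose ratio is $v(0)$. This proves the claim.

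Now $v(0)=v(x)$ whenever $d(0,x)=1$. By translation invariance, $x\mapsto\overline Q^0(v(0)d(0,x))$ is even. Since $\psi'$ is odd, \eqref{kflux} tends to zero as $N\to\infty$. By \eqref{kendall} and Lemma \ref{l:bruhat}, $\Delta_i\kappa=0$ almost surely for every $i$, and the same holds in every translate of $\Lambda$.

Thus, on the support of $\overline Q$, no map annihilates discrepancies between any $\eta^{[y]}$ and any $\eta'^{[z]}$. By (S) and (I), all these pairs are comparable. If $y\prec z$ and $z\prec'y$, then $(\eta^{[y]},\eta'^{[z]})$ has a positive discrepancy at $z$ and a negative one at $y$. This is impossible, so the two orders coincide.
\end{proof}

\end{document}
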